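\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{satupper}{Theorem 1}
\newtheorem*{satlower}{Theorem 2}
\newtheorem*{collower}{Theorem 5}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{H}
\DeclareMathOperator{\Inf}{I}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Poi}{Poi}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qkSAT}{\ensuremath{(q,k)}\textnormal{-\textsc{SAT}}}

\title{Tight Sample Complexity Bounds for Testing\\ Satisfiability and Colorability}
\author{Claude}
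\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blais and Seth (STOC 2024) used hypergraph containers to show that satisfiability of constraint satisfaction problems with arity $q$ and alphabet size $k$ can be $\epsilon$-tested from $\widetilde O(kq^3/\epsilon)$ random variables. We determine the sample complexity of this problem and of its best-known special case.

First, we show that the sample complexity of testing satisfiability is
\[
\Theta\!\left(\frac{q^2\log^2 k}{\epsilon}\right)
\]
for all $q,k\ge2$ and $\epsilon\le1/80$, with absolute implied constants. The upper bound is achieved by the natural one-sided tester, and the lower bound holds for adaptive two-sided testers. The main tool is an entropy inequality that takes the place of the container lemma.

Second, we show that the one-sided sample complexity of testing $k$-colorability of graphs is $\Theta(\log^2k/\epsilon)$ for all $k\ge2$ and all $\epsilon\le c/k$, where $c>0$ is an absolute constant. The previous bounds were $O(k\log k/\epsilon)$ and $\Omega(\log k/\epsilon)$. Our result disproves the conjecture of Kushnir and Shapira that the latter is tight.
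\end{abstract}

\section{Introduction}

When a dense constraint satisfaction problem (CSP) is far from satisfiable, a small random set of its variables already induces an unsatisfiable instance. Goldreich, Goldwasser, and Ron~\cite{GGR98} gave a polynomial bound on the size of this set for graph coloring in their foundational work on property testing, and Alon and Shapira~\cite{AS03} extended the result to general CSPs. Finding the right size of the set has been an open problem since then.

Blais and Seth~\cite{BS23,BS24} brought the container method to this problem. They encode a solution of the sampled instance by a short fingerprint, which determines a container for the rest of the sample. Their analysis gives a nearly optimal dependence on the distance parameter, but it is linear in the size of the alphabet. Subsampling theorems for the optimum of a CSP~\cite{BHHS11,BCC26} are polylogarithmic in the size of the alphabet, but lose large powers of the other parameters.

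Can one analysis have both advantages? And how large does the sample really have to be? We answer both questions.

\subsection{Results}

\paragraph{Testing satisfiability and related properties.}
An instance of \qkSAT{} has $n$ variables over an alphabet of size $k$, and each of its constraints involves $q$ variables. It is $\epsilon$-far from satisfiable if every assignment falsifies at least $\epsilon\binom nq$ constraints. The natural canonical tester draws a random set of variables and accepts if the instance induced on them is satisfiable. (See Section~\ref{sec:prelim} for the definitions.)

\begin{theorem}\label{thm:upper}
For all $q,k\ge2$ and $0<\epsilon\le1$, the natural canonical tester $\epsilon$-tests \qkSAT{} with sample complexity $O(q^2\log^2k/\epsilon)$.
\end{theorem}

No other tester does better.

\begin{theorem}\label{thm:lower}
For all $q,k\ge2$, $0<\epsilon\le1/80$, and sufficiently large $n$, every $\epsilon$-tester for \qkSAT{} inspects $\Omega(q^2\log^2k/\epsilon)$ variables, even if it is adaptive and has two-sided error.
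\end{theorem}

For fixed $q$ and $k$, Alon and Shapira~\cite{AS03} proved an upper bound of $O(1/\epsilon^2)$, which Sohler~\cite{Soh12} reduced to $\widetilde O(1/\epsilon)$. The hidden factors in both bounds are at least exponential in $q$. The best bounds before this work were
\[
O\!\left(\frac{kq^3}{\epsilon}\log^2\frac{kq}{\epsilon}\right)
\qquad\text{and}\qquad
\widetilde O\!\left(\frac{q^{12}\log^2k}{\epsilon^7}\right),
\]
due respectively to Blais and Seth~\cite{BS24} and to Bernasconi, Castiglioni, Celli, Farina, and Malavolta~\cite{BCC26}. (The second is stated for distance $\epsilon n^q$, which is a stronger promise than ours.) Theorem~\ref{thm:upper} improves on both. The question of whether $\mathrm{polylog}(k)\cdot\widetilde O(q/\epsilon)$ samples suffice is recorded in~\cite{BCC26}. With distance normalized as in~\cite{BS24}, our theorems show that the dependence on $k$ and $\epsilon$ is as hoped, but that the dependence on $q$ is quadratic.\footnote{The instances behind Theorem~\ref{thm:lower} also show that a subsampling theorem for the optimum of a CSP needs $\Omega(\log^2k)$ variables, even for $q=2$ and a small constant error. So the dependence on $k$ in~\cite{BCC26} is essentially optimal, and the sample size $\epsilon^{-O(1)}\log k$ with which~\cite{BHHS11} is quoted in~\cite[Section 7.2]{AIM14} is too small in general.}

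The reductions in~\cite{BS24} turn Theorem~\ref{thm:upper} into bounds for two families of graph and hypergraph properties.

\begin{corollary}\label{cor:col}
The $k$-colorability of $q$-uniform hypergraphs can be $\epsilon$-tested with one-sided error and sample complexity $O(q^2\log^2k/\epsilon)$.
\end{corollary}

\begin{corollary}\label{cor:shpp}
Every semi-homogeneous graph partition property with $k\ge2$ parts can be $\epsilon$-tested with one-sided error and sample complexity $O(\log^2k/\epsilon)$.
\end{corollary}

The earlier bounds in the setting of Corollary~\ref{cor:shpp} were $\widetilde O(k/\epsilon)$ with one-sided error~\cite{BS24} and $\widetilde O(\log k/\epsilon^7)$ with two-sided error~\cite{FR21}.

\paragraph{Testing graph colorability.}
Graph coloring uses only inequality constraints, so one might expect it to need fewer samples than general satisfiability. For one-sided testers, this is not the case.

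\begin{theorem}\label{thm:col}
There is a constant $c>0$ such that for all $k\ge2$, $0<\epsilon\le c/k$, and sufficiently large $n$, the one-sided sample complexity of $\epsilon$-testing $k$-colorability of graphs is $\Theta(\log^2k/\epsilon)$.
\end{theorem}

Every graph can be made $k$-colorable by deleting fewer than $n^2/(2k)$ edges, so the theorem covers the whole non-trivial range of $\epsilon$ up to the constant $c$.

Alon and Krivelevich~\cite{AK02} proved the bounds $O(k\log k/\epsilon^2)$ and $\Omega(1/\epsilon)$ for this problem, and Blais and Seth~\cite{BS23} obtained $\widetilde O(k/\epsilon)$. Gishboliner and Shapira~\cite{GS25} posed the problem of finding the optimal bound, and asked in particular whether it is $\mathrm{polylog}(k)\cdot\widetilde O(1/\epsilon)$. Kushnir and Shapira~\cite{KS26} then proved the bounds $O(k\log(1/\epsilon)/\epsilon)$ and $\Omega(\log k/\epsilon)$ and conjectured that the lower bound is tight. Most recently, Xu~\cite{Xu26} reduced the upper bound to $O(k\log k/\epsilon)$. Theorem~\ref{thm:col} answers the question of~\cite{GS25} and disproves the conjecture of~\cite{KS26}. Unlike Theorem~\ref{thm:lower}, its lower bound is proved only for one-sided testers.

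\subsection{Techniques: An Entropy Lemma and Two Constructions}

\paragraph{An entropy lemma for satisfiability.}
Suppose that the sample has a solution. We transform this solution continuously into an assignment to all the variables: we take weight away from the sampled variables and give it to the full set of variables, choosing their values greedily. This is a variant of the greedy extension arguments of~\cite{GGR98,MS08}. The cost of a value is the probability that it creates the first conflict in a random set of $O(q)$ assigned variables, and the cost of a variable is the cost of its best value.

The procedure succeeds if the average cost of all variables is not much larger than the average cost of the sampled ones. The costs depend on the sample, so we must show that they carry little information about it. This is the role of the following lemma, in which $\Ent$ denotes entropy and $\KL$ denotes relative entropy.

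\begin{lemma}\label{lem:entropy}
Let $\pi$ be a distribution on a finite set $\Omega$, and let $B_{i,a}\subseteq\Omega$ for $i\in[N]$ and $a\in[k]$. Let $P$ be a random distribution on $\Omega$ that takes finitely many values, all of which satisfy $\KL(P\|\pi)\le K$. Define
\[
g(i)=\min_{a\in[k]}P(B_{i,a}),\qquad U_j=\{i\in[N]:g(i)\ge2^{-j}\},\qquad T=\E\sum_{i=1}^N g(i).
\]
Then, with $\ell=\lceil\ln 2k\rceil$,
\[
\sum_{j\ge0}2^{-j}\Ent(U_j)\le32\,\ell K+48\,T.
\]
\end{lemma}

The set $U_j$ can be recovered approximately from $O(2^j\log k)$ independent draws from $P$, and each draw reveals at most $K$ units of information. This way of compressing a distribution is familiar from margin bounds in learning theory~\cite{SFBL98,LSM01}. Applied to each $j$ separately, it would lose a factor of $\log(1/\epsilon)$. To avoid the loss, we charge all scales to a single budget $K$ by the telescoping argument used to prove lower bounds for priority encoding and multilevel diversity coding~\cite{ABELS96,RYH97}. The resulting trade-off between scales plays the part of the trade-off between fingerprint size and container size in~\cite{BS24,Xu26}. In our application $K=O(q\log k)$, and $\ell$ supplies the second factor of $\log k$.

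\paragraph{Hard instances.}
For Theorem~\ref{thm:lower}, we arrange for variables that each hold $O(\log k)$ bits to agree on $q$ binary matrices with $\Theta(\log^2k)$ entries each. A few special variables each impose one linear equation on these entries. As in the lower bounds for bipartiteness~\cite{BT04}, random equations look consistent until the tester finds a cycle among them.

For Theorem~\ref{thm:col}, we use a symplectic graph over $\F_2$ (see~\cite{TW06}) with chromatic number $\Theta(k)$. It has $2^{\Omega(\log^2k)}$ large independent sets. We show that this freedom lets us color a random sample of $\gamma k\log^2k$ vertices with only $O(\sqrt\gamma\,k)$ colors. To reach all values of $\epsilon$, we combine this graph with the locally $3$-colorable graphs of Erd\H{o}s~\cite{Erd62}.

\section{Preliminaries}\label{sec:prelim}

Implied constants are absolute unless we say otherwise, and we do not try to optimize them. Entropies use natural logarithms.

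\paragraph{Testing satisfiability.}
A CSP $\phi$ has a set $V$ of $n$ variables with values in $[k]$. As in~\cite{BS24}, each $q$-subset of $V$ carries at most one constraint, which is an arbitrary predicate. (Several predicates on the same set are replaced by their conjunction.) We write $\phi[S]$ for the CSP formed by the constraints that lie within $S\subseteq V$.

An \emph{$\epsilon$-tester} accepts satisfiable instances and rejects $\epsilon$-far instances, each with probability at least $2/3$. It has \emph{one-sided error} if it always accepts satisfiable instances. A \emph{canonical} tester sees only $\phi[S]$ for a uniformly random set $S$ of size $s$, and $s$ is its \emph{sample complexity}. (It reads the whole input if $s>n$.) An \emph{adaptive} tester chooses the variables of $S$ one at a time, and sees all the constraints among those chosen so far.

\paragraph{Testing graph and hypergraph properties.}
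A graph is $\epsilon$-far from a property if at least $\epsilon n^2$ edges must be changed to obtain the property. For $q$-uniform hypergraphs we use $\epsilon\binom nq$ instead. A hypergraph is $k$-colorable if its vertices have a $k$-coloring with no monochromatic edge. A \emph{semi-homogeneous partition property} asks for a partition of the vertices into $k$ parts, where each part and each pair of parts is specified to be complete, empty, or unrestricted.

A one-sided canonical tester for $k$-colorability must accept every $k$-colorable sample, since adding isolated vertices to the sample gives a $k$-colorable input. So the one-sided sample complexity is the least $s$ for which $\Pr[G[S]\text{ is $k$-colorable}]\le1/3$ for every $\epsilon$-far graph $G$.

\paragraph{Probability and entropy.}
We use the Chernoff bound $\Pr[X\le\E X/2]\le e^{-\E X/8}$ for binomial and Poisson random variables. Besides the chain rule and the data processing inequality, we use two consequences of the non-negativity of relative entropy. First, $\Ent(X\mid Y)\le\E[-\ln Q(X\mid Y)]$ for every conditional distribution $Q$. Second, the mutual information $\Inf(X;Y)$ is at most the expected relative entropy of the law of $Y$ given $X$ with respect to any fixed distribution.

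For a non-negative measure $\mu$ on a finite set, let $|\mu|$ be its total mass. Let $\Poi(\mu)$ be the law of the random multiset in which the multiplicities of the elements $z$ are independent Poisson variables with means $\mu(z)$. For a positive measure $\lambda$, direct calculation gives
\begin{align}
\KL(\Poi(\mu)\|\Poi(\lambda))&=\sum_z\Big(\mu(z)\ln\frac{\mu(z)}{\lambda(z)}-\mu(z)+\lambda(z)\Big),\label{eq:poiKL}\\
\E_{\Poi(\lambda)}\left[\frac{d\Poi(\mu)}{d\Poi(\lambda)}\cdot\frac{d\Poi(\mu')}{d\Poi(\lambda)}\right]&=\exp\sum_z\frac{(\mu(z)-\lambda(z))(\mu'(z)-\lambda(z))}{\lambda(z)}.\label{eq:poi2}
\end{align}
Finally, the Poincar\'e inequality for Poisson processes~\cite[Chapter 18]{LP17} implies that if adding one element to a multiset changes a function $f$ by at most $1$, then $\Var_{\Poi(\lambda)}f\le|\lambda|$.

\section{Satisfiability Testing}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. We first prove the entropy lemma. We then use it to show that a random sample represents the costs of all the variables well. Lastly, we show that a satisfiable sample of an $\epsilon$-far instance cannot represent them well.

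\subsection{Proof of the Entropy Lemma}

We need a version of Fano's inequality for random sets in which the size of the ground set does not appear.

\begin{proposition}\label{prop:fano}
Let $U$ and $\widehat U$ be random subsets of $[N]$, and let $Z$ be a random variable with finitely many values. Suppose that $\Pr[i\notin\widehat U\mid U,Z]\le1/2$ whenever $i\in U$. Then
\[
\Ent(U\mid\widehat U,Z)\le\tfrac12\Ent(U\mid Z)+\E|U|+\E|\widehat U|.
\]
\end{proposition}

\begin{proof}
Let $\theta_i=\Pr[i\in U\mid Z,\,U\cap[i-1]]$. Given $\widehat U$, $Z$, and $U\cap[i-1]$, predict the event $i\in U$ with probability $1/2$ if $i\in\widehat U$ and with probability $\theta_i$ otherwise. These predictions define a conditional distribution for $U$, so
\[
\Ent(U\mid\widehat U,Z)\le\E|\widehat U|\ln2+\sum_i\E\Big[\one_{i\in U\setminus\widehat U}\ln\frac1{\theta_i}\Big]+\sum_i\E\Big[\one_{i\notin U}\ln\frac1{1-\theta_i}\Big].
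\]
Since $\theta_i$ is a function of $(U,Z)$, the first sum is at most $\frac12\sum_i\E[\one_{i\in U}\ln(1/\theta_i)]$. By the chain rule, this is at most $\frac12\Ent(U\mid Z)$. The second sum equals $\sum_i\E[(1-\theta_i)\ln\frac1{1-\theta_i}]$, which is at most $\sum_i\E\theta_i=\E|U|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $Z_j=(U_0,\dots,U_{j-1})$ and $h_j=\Ent(U_j\mid Z_j)$. Since $\Ent(U_j)\le h_0+\dots+h_j$, it suffices to show that
\begin{equation}\label{eq:goal}
\sum_{j\ge0}2^{-j}h_j\le16\,\ell K+24\,T.
\end{equation}
Given $P$, let $\omega_1,\omega_2,\dots$ be independent draws from $P$. Set $t_j=8\ell\,2^j$, write $\omega^j=(\omega_1,\dots,\omega_{t_j})$, and let $\iota_j=\Inf(U_j;\omega^j\mid Z_j)$.

We first bound the information that the draws reveal. Let $A_j=\Ent(\omega^j\mid Z_j)/t_j$. The two halves of $\omega^{j+1}$ have the same joint distribution with $Z_{j+1}$. So by subadditivity,
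\[
A_j-\frac{\iota_j}{t_j}=\frac{\Ent(\omega^j\mid Z_{j+1})}{t_j}\ge\frac{\Ent(\omega^{j+1}\mid Z_{j+1})}{2t_j}=A_{j+1}.
\]
We have $A_0\le\Ent(\omega_1)$. Since $Z_j$ is a function of $P$, we also have $A_j\ge\Ent(\omega_1\mid P)$ for all $j$. Telescoping gives $\sum_j\iota_j/t_j\le\Inf(P;\omega_1)\le K$, that is,
\begin{equation}\label{eq:budget}
\sum_{j\ge0}2^{-j}\iota_j\le8\ell K.
\end{equation}

Next we show that $\omega^j$ reveals much of $U_j$. Let $\widehat U_j$ be the set of indices $i$ such that, for every $a\in[k]$, at least $4\ell$ of the draws in $\omega^j$ lie in $B_{i,a}$. Condition on $P$. If $i\in U_j$, then each of these $k$ counts is binomial with mean at least $8\ell$, so $i\notin\widehat U_j$ with probability at most $ke^{-\ell}\le1/2$. Proposition~\ref{prop:fano} now gives
\[
h_j-\iota_j=\Ent(U_j\mid\omega^j,Z_j)\le\Ent(U_j\mid\widehat U_j,Z_j)\le\tfrac12h_j+\E|U_j|+\E|\widehat U_j|,
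\]
and so
\begin{equation}\label{eq:hj}
h_j\le2\big(\iota_j+\E|U_j|+\E|\widehat U_j|\big).
\end{equation}

It remains to bound the sizes of the sets. For every $i$,
\begin{equation}\label{eq:layers}
g(i)\le\sum_{j\ge0}2^{-j}\one_{i\in U_j}\le2g(i),
\end{equation}
so $\sum_j2^{-j}\E|U_j|\le2T$. For $\widehat U_j$, condition on $P$ again and let $\xi$ count the draws in $\omega^j$ that lie in a set $B_{i,a}$ of probability $g(i)$. Then
\[
\Pr[i\in\widehat U_j\mid P]\le\frac{\E[\xi(\xi-1)\mid P]}{4\ell(4\ell-1)}\le\frac{(t_jg(i))^2}{12\ell^2}\le6\cdot4^jg(i)^2.
\]
Use this bound when $2^jg(i)\le1/2$ and the trivial bound $1$ otherwise. The two geometric series give $\sum_j2^{-j}\Pr[i\in\widehat U_j\mid P]\le6g(i)+4g(i)$. Hence $\sum_j2^{-j}\E|\widehat U_j|\le10T$. Together with \eqref{eq:budget} and \eqref{eq:hj}, these estimates prove \eqref{eq:goal}.
\end{proof}

\subsection{Sampling Lemma}

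Fix a CSP $\phi$. A \emph{literal} is a pair $(x,a)\in V\times[k]$. A set of literals is \emph{violating} if it contains $q$ literals on distinct variables that falsify the constraint on those variables. Let $\Omega$ be the family of all sets of literals, and define
\[
B_{x,a}=\{\omega\in\Omega:\ \omega\text{ is not violating and }\omega\cup\{(x,a)\}\text{ is violating}\}.
\]
For a non-negative measure $\mu$ on the literals, let $P_\mu$ be the law of the set of literals that occur in a draw from $\Poi(\mu)$. The \emph{cost} of a variable $x$ is
\[
g_\mu(x)=\min_{a\in[k]}P_\mu(B_{x,a}).
\]

For the rest of the section, set
\[
L=\lceil e^{100}\rceil,\qquad b=8q,\qquad \ell=\lceil\ln2k\rceil,\qquad K=(L+2)\,b\ln(ek).
\]
Let $m$ be a positive integer and let $X=(X_1,\dots,X_{Lm})$ be a sequence of variables. We call $\mu$ \emph{admissible} for $X$ if
\[
\sum_{a\in[k]}\mu(x,a)\le b\left(\frac1n+\frac{|\{i:X_i=x\}|}{m}\right)\qquad\text{for all }x\in V.
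\]
The \emph{defect} of $X$ is
\[
\Delta(X)=\max_{\mu\text{ admissible}}\left(\frac1n\sum_{x\in V}g_\mu(x)-\frac1m\sum_{i=1}^{Lm}g_\mu(X_i)\right).
\]
The maximum exists by compactness. The second term is $L$ times the average cost of the sampled variables, and this slack is what makes a bound of order $1/m$ possible.

\begin{lemma}[Sampling Lemma]\label{lem:sampling}
Let $X$ be uniformly distributed in $V^{Lm}$, and let $\cE$ be an event of probability $p>0$ that is determined by $X$. Then
\[
\E[\Delta(X)\mid\cE]\le\frac{\ell K+\ln(1/p)}{m}.
\]
\end{lemma}

\begin{proof}
We use a ghost sample, as in~\cite{VC71}. Let $N=(L+1)m$ and let $Y$ be uniform in $V^N$. Split $[N]$ into $m$ blocks of size $L+1$, and let $J$ consist of one independent uniformly random index from each block. Take $X$ to be the subsequence of $Y$ outside $J$. Then $X$ is uniform, and the $m$ entries of $Y$ inside $J$ are uniform and independent of $X$. For each value of $X$, fix a measure $\mu_X$ that attains $\Delta(X)$, and set $g(i)=g_{\mu_X}(Y_i)$. Then
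\begin{equation}\label{eq:ghost}
m\E[\Delta(X)\mid\cE]=\E\Big[\sum_{i\in J}g(i)-\sum_{i\notin J}g(i)\ \Big|\ \cE\Big].
\end{equation}

Fix $y\in V^N$ with $p_y=\Pr[\cE\mid Y=y]>0$. Until the last paragraph of the proof, we condition on both $Y=y$ and $\cE$, so that only $J$ is random. Define
\[
\lambda(x,a)=\frac bk\left(\frac1n+\frac{|\{i:y_i=x\}|}{m}\right).
\]
This measure does not depend on $J$, and $|\lambda|=(L+2)b$. Admissibility gives $\mu_X\le k\lambda$ pointwise and $|\mu_X|\le|\lambda|$. By \eqref{eq:poiKL} and data processing,
\[
\KL(P_{\mu_X}\|P_\lambda)\le|\mu_X|\ln k+|\lambda|\le K.
\]
So Lemma~\ref{lem:entropy} applies to $P=P_{\mu_X}$ and the sets $B_{y_i,a}$. Let $U_j$ and $T$ be as in that lemma, and let $T_J=\E\sum_{i\in J}g(i)$.

Consider a fixed set $u\subseteq[N]$. Before the conditioning on $\cE$, the expectation of $e^{100|u\cap J|}$ is
\[
\prod_{\text{blocks }Q}\left(1+(e^{100}-1)\frac{|u\cap Q|}{L+1}\right)\le e^{|u|}.
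\]
After the conditioning, it is therefore at most $e^{|u|}/p_y$. Writing $r_j(u)=\Pr[U_j=u]$ and using Jensen's inequality, we get
\begin{align*}
\E\big[100|U_j\cap J|-|U_j|\big]-\Ent(U_j)
&\le\ln\E\big[r_j(U_j)\,e^{100|U_j\cap J|-|U_j|}\big]\\
&\le\ln\sum_ur_j(u)\E\big[e^{100|u\cap J|-|u|}\big]\le\ln(1/p_y).
\end{align*}
Multiply by $2^{-j}$ and sum over $j$. By \eqref{eq:layers} and Lemma~\ref{lem:entropy},
\[
100\,T_J-2T\le32\,\ell K+48\,T+2\ln(1/p_y).
\]
It follows that $T_J-(T-T_J)\le\ell K+\ln(1/p_y)$.

Now average over $y$, conditioning only on $\cE$. The left-hand side becomes \eqref{eq:ghost}. On the right-hand side, $\E[\ln(1/p_Y)\mid\cE]\le\ln\E[1/p_Y\mid\cE]\le\ln(1/p)$.
\end{proof}

\subsection{Extension Procedure}

\begin{lemma}[Extension Lemma]\label{lem:extension}
Suppose that $n\ge8q$ and that $\phi$ is $\epsilon$-far from satisfiable. If $\phi[\{X_1,\dots,X_{Lm}\}]$ is satisfiable, then $\Delta(X)\ge\epsilon/(16q)$.
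\end{lemma}

\begin{proof}
Let $F(\mu)$ be the probability that a set drawn from $P_\mu$ is violating. This is a polynomial in the quantities $e^{-\mu(x,a)}$, so it is smooth. Raising $\mu(x,a)$ by $h$ has the effect of adding the literal $(x,a)$ independently with probability $1-e^{-h}$. Hence
\begin{equation}\label{eq:derivative}
\frac{\partial F}{\partial\mu(x,a)}=P_\mu(B_{x,a}).
\end{equation}

Let $\sigma$ be a satisfying assignment of the sampled variables. Writing $\delta_z$ for the unit mass at $z$, start from
\[
\mu_0=\frac bm\sum_{i=1}^{Lm}\delta_{(X_i,\sigma(X_i))},
\]
which has $F(\mu_0)=0$. Take a large integer $M$ and set $h=b/M$. For $t=0,\dots,M-1$, let $a_t(x)$ be a value that minimizes $P_{\mu_t}(B_{x,a})$, and define
\[
\mu_{t+1}=\mu_t+\frac hn\sum_{x\in V}\delta_{(x,a_t(x))}-\frac hm\sum_{i=1}^{Lm}\delta_{(X_i,\sigma(X_i))}.
\]
Then $\mu_t=(1-t/M)\mu_0+\rho_t$, where $\rho_t$ is non-negative and gives total mass $th/n$ to the literals of each variable. So every $\mu_t$ is admissible. By \eqref{eq:derivative} and the inequality $P_{\mu_t}(B_{X_i,\sigma(X_i)})\ge g_{\mu_t}(X_i)$, Taylor's theorem gives
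\[
F(\mu_{t+1})-F(\mu_t)\le h\,\Delta(X)+C_0h^2,
\]
where $C_0$ may depend on $\phi$ and $X$ but not on $M$ or $t$. Summing over $t$,
\begin{equation}\label{eq:flow}
F(\rho_M)\le b\,\Delta(X)+C_0b^2/M.
\end{equation}

We claim that $F(\rho_M)\ge\epsilon/2$. In a draw from $\Poi(\rho_M)$, each variable $x$ independently receives a Poisson number of literals with mean $b/n$. Their values are independent draws from the distribution proportional to $\rho_M(x,\cdot)$. Draw the first value $\tau(x)$ for every $x\in V$ in advance, and let $A$ be the set of variables that receive at least one literal. The set $A$ is independent of the assignment $\tau$. Its size is binomial with mean $n(1-e^{-b/n})\ge b/2=4q$, so $|A|\ge q$ with probability at least $1-e^{-q/2}>1/2$. Given this event, a random $q$-subset of $A$ is a uniform $q$-subset of $V$ that is independent of $\tau$. Since $\phi$ is $\epsilon$-far, $\tau$ falsifies a constraint on this subset with probability at least $\epsilon$. This proves the claim.

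Letting $M\to\infty$ in \eqref{eq:flow} gives $\Delta(X)\ge\epsilon/(2b)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{satupper}[Precise formulation]
There are constants $C,c>0$ such that the following holds for all $q,k\ge2$ and $0<\epsilon\le1$. If an instance $\phi$ of \qkSAT{} is $\epsilon$-far from satisfiable and $S$ is a uniformly random set of $s$ variables, where $Cq^2\ln^2k/\epsilon\le s\le n$, then
\[
\Pr[\phi[S]\text{ is satisfiable}]\le e^{-c\epsilon s/q}\le1/3.
\]
\end{satupper}

\begin{proof}
For large enough $C$ we have $n\ge8q$ and $m=\lfloor s/L\rfloor\ge s/(2L)$. We can couple $S$ with a uniform sequence $X\in V^{Lm}$ so that $S$ contains all entries of $X$. It thus suffices to bound the probability $p$ that the entries of $X$ induce a satisfiable instance. If $p>0$, then Lemmas~\ref{lem:sampling} and~\ref{lem:extension} give
\[
\frac{\epsilon}{16q}\le\frac{\ell K+\ln(1/p)}m,
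\qquad\text{so}\qquad
p\le\exp\left(\ell K-\frac{\epsilon s}{32Lq}\right).
\]
Since $\ell K=O(q\ln^2k)$, the theorem follows with $c=1/(64L)$ when $C$ is large enough.
\end{proof}

\begin{remark}
The exponent is also optimal up to a constant factor when $\epsilon\le1/2$. Mark a $2\epsilon/q$ fraction of the variables, and put an unsatisfiable constraint on each $q$-set that contains a marked variable. This instance is $\epsilon$-far. For large $n$, the sample misses all marked variables with probability $e^{-O(\epsilon s/q)}$.
\end{remark}

\subsection{Proofs of Corollaries~\ref{cor:col} and~\ref{cor:shpp}}

We recall the reductions from~\cite{BS24}. Both have one variable for each vertex, so sampling variables is the same as sampling vertices.

\begin{proof}[Proof of Corollary~\ref{cor:col}]
For each edge, require that its $q$ variables are not all equal. The constraints falsified by an assignment are exactly its monochromatic edges. So the CSP is satisfiable if the hypergraph is $k$-colorable, and it is $\epsilon$-far if the hypergraph is. Now apply Theorem~\ref{thm:upper}.
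\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shpp}]
The value of a variable is the part of its vertex. For each pair of vertices, require that their parts allow the edge or non-edge between them. If the graph has the property, then the CSP is satisfiable. For any assignment, flipping the pairs with falsified constraints gives a graph with the property. So an $\epsilon$-far graph gives an $\epsilon$-far CSP, and we apply Theorem~\ref{thm:upper} with $q=2$.
\end{proof}

\section{Lower Bound for Testing Satisfiability}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. We define two distributions on instances, show that one is satisfiable and the other is far from satisfiable, and then show that they look alike on few variables.

\subsection{Construction}

Let $m$ be the largest integer with $2^{2m-1}\le k$, so that $m\ge1$ and $m=\Theta(\log k)$. Let $\eta=40\epsilon/q$, and note that $q\eta\le1/2$. A \emph{position} is a triple $u=(h,i,j)\in[q]\times[m]\times[m]$. For a tuple $Z=(Z_1,\dots,Z_q)$ of $m\times m$ matrices over $\F_2$, let $Z(u)$ be the $(i,j)$ entry of $Z_h$.

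Each variable has a \emph{type}, of one of two kinds.
\begin{itemize}
\item A \emph{witness} has a type $(h,w)\in[q]\times\F_2^m$. Its value is a vector $v\in\F_2^m$. The intended value is $Z_hw$.
\item An \emph{equation} has a type $(u,u',\beta)$, where $u=(h,i,j)$ and $u'=(h',i',j')$ are positions and $\beta\in\F_2$. Its value is a pair $(y,y')\in\F_2^m\times\F_2^m$ with $y_j+y'_{j'}=\beta$. The intended value consists of row $i$ of $Z_h$ and row $i'$ of $Z_{h'}$.
\end{itemize}
Each type has at most $2^{2m-1}\le k$ values, and we fix a surjection from $[k]$ onto them. An equation as above \emph{clashes} with a witness of type $(h^*,w)$ and value $v$ if
\[
\big(h^*=h\text{ and }v_i\ne\langle y,w\rangle\big)\qquad\text{or}\qquad\big(h^*=h'\text{ and }v_{i'}\ne\langle y',w\rangle\big).
\]
The constraint on each $q$-set of variables says that no two of them clash.

To generate an instance, let each variable independently be an equation with probability $\eta$ and a witness otherwise. Witnesses get uniformly random types. Equations get independent uniformly random positions $u$ and $u'$. In the distribution $\mathcal D_{\rm yes}$, we draw one uniformly random tuple $Z$ and set $\beta=Z(u)+Z(u')$ in every equation. In the distribution $\mathcal D_{\rm no}$, the bits $\beta$ are independent and uniform.

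The intended values satisfy every instance drawn from $\mathcal D_{\rm yes}$.

\subsection{Distance from Satisfiability}

\begin{lemma}\label{lem:far}
An instance drawn from $\mathcal D_{\rm no}$ is $\epsilon$-far from satisfiable with probability $1-o(1)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, the frequency of every type is within $o(1)$ of its probability. Assume that this holds and fix any assignment. It determines an empirical distribution of values for each type. Consider $q$ independent draws, each consisting of a type chosen as in $\mathcal D_{\rm no}$ and a value chosen from the distribution for that type. The fraction of falsified constraints is within $o(1)$ of the probability that two of these draws clash, uniformly over all assignments.

For $h\in[q]$, $i\in[m]$, and $y\in\F_2^m$, let $e_{h,i}(y)=\Pr[v_i\ne\langle y,w\rangle]$, where $w$ is uniform and $v$ is a random value of type $(h,w)$. Two distinct linear forms disagree on half of all vectors $w$, so $e_{h,i}(y)+e_{h,i}(\tilde y)\ge1/2$ whenever $y\ne\tilde y$. Define $Z$ by taking row $i$ of $Z_h$ to be a minimizer of $e_{h,i}$. Every other vector $y$ then has $e_{h,i}(y)\ge1/4$.

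The $q$ draws include exactly one equation with probability $q\eta(1-\eta)^{q-1}\ge q\eta/2$. Given this, the equation has $\beta\ne Z(u)+Z(u')$ with probability $1/2$. In that case one of its two vectors differs from the corresponding row of $Z$. Each of the $q-1$ witnesses then clashes with it independently with probability at least $1/(4q)$. So the probability of a clash is at least
\[
\frac{q\eta}4\left(1-\Big(1-\frac1{4q}\Big)^{q-1}\right)\ge\frac{q\eta}4\big(1-e^{-1/8}\big)\ge\frac{q\eta}{36}=\frac{10}9\epsilon.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{satlower}[Precise formulation]
Let $q,k\ge2$ and $0<\epsilon\le1/80$, and let $m=\lfloor(1+\log_2k)/2\rfloor$. For all sufficiently large $n$, every $\epsilon$-tester for \qkSAT{} inspects more than $q^2m^2/(400\epsilon)$ variables on some input.
\end{satlower}

\begin{proof}
Let $M=qm^2$ be the number of positions. Suppose that a tester inspects $s\le q^2m^2/(400\epsilon)=M/(10\eta)$ variables. We may give it the types of these variables, as they determine all the constraints that it sees. The types are independent and identically distributed in $\mathcal D_{\rm no}$, and also in $\mathcal D_{\rm yes}$ once $Z$ is fixed. So adaptivity has no effect on the distribution of the sequence of types.

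Form a multigraph on the positions with an edge $uu'$ for each inspected equation. We count loops and pairs of parallel edges as cycles. A cycle of length $t\ge1$ is specified by $t$ of the inspected variables in order, with an orientation for each. These variables are all equations with probability $\eta^t$, and their endpoints then match up with probability $M^{-t}$. So there is a cycle with probability at most
\[
\sum_{t\ge1}(2s\eta/M)^t\le\sum_{t\ge1}5^{-t}=1/4.
\]
Everything except the bits $\beta$ has the same distribution in the two cases. When the multigraph is a forest, the sums $Z(u)+Z(u')$ over its edges are independent and uniform, so the bits have the same distribution too. The acceptance probabilities on $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$ therefore differ by at most $1/4$. By Lemma~\ref{lem:far}, they must differ by at least $1/3-o(1)$, a contradiction.
\end{proof}

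\section{Lower Bound for Testing Colorability}\label{sec:col}

In this section we prove Theorem~\ref{thm:col}. We first show that random samples of the symplectic graph need unexpectedly few colors. We then build, for each $\epsilon$, a graph that is $\epsilon$-far from $k$-colorable out of many copies of the symplectic graph.

\subsection{The Symplectic Graph}

Let $D=2^d$. The graph $W$ has as vertices the $D(D-1)$ pairs $(x,y)\in\F_2^d\times\F_2^d$ with $x\ne0$. Two vertices $(x,y)$ and $(x',y')$ are adjacent when $\langle x,y'\rangle+\langle x',y\rangle=1$. For every symmetric $d\times d$ matrix $M$ over $\F_2$, the set
\[
I_M=\{(x,Mx):x\ne0\}
\]
is independent. We record some standard facts.

\begin{proposition}\label{prop:symplectic}
\leavevmode
\begin{enumerate}
\item The graph $W$ is $D$-colorable.
\item Every set $C$ of vertices of $W$ spans at least $|C|(|C|-D)/4$ edges.
\item If $M$ is a uniformly random symmetric matrix and $\kappa=\dim\ker M$, then $\E[2^\kappa-1]=(D-1)/D$ and $\Pr[\kappa\ge j]\le4\cdot2^{-j(j+1)/2}$ for all $j\ge0$.
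\end{enumerate}
\end{proposition}

\begin{proof}
Identify $\F_2^d$ with the field $\F_D$. For $z\in\F_D$, let $M_z$ be the matrix of the symmetric bilinear form $(x,x')\mapsto\mathrm{Tr}(zxx')$. The difference of any two of these matrices is invertible, so the $D$ sets $I_{M_z}$ partition the vertices.

The matrix with entries $(-1)^{\langle x,y'\rangle+\langle x',y\rangle}$, indexed by all of $\F_2^{2d}$, is a Hadamard matrix and has operator norm $D$. If $C$ spans $e(C)$ edges, then evaluating its quadratic form on the indicator of $C$ gives $|C|^2-4e(C)\le D|C|$.

For the last part, a change of basis shows that a fixed $j$-dimensional subspace lies in $\ker M$ with the same probability as the span of the first $j$ coordinate vectors. This probability is $2^{-jd+\binom j2}$. The case $j=1$ gives the expectation. A union bound over the at most $4\cdot2^{j(d-j)}$ subspaces of dimension $j$ gives the tail bound.
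\end{proof}

\subsection{Coloring a Random Sample}

Let $\lambda_t$ be the uniform measure of total mass $t$ on the vertices of $W$. For a multiset $\Pi$ of vertices, let $\chi(\Pi)$ be the chromatic number of the subgraph that it induces.

\begin{lemma}\label{lem:chromatic}
Let $d$ be sufficiently large, and set $t_i=i^2d^2/(40D)$. For every integer $0\le i\le D$, a multiset $\Pi$ drawn from $\Poi(\lambda_{t_i})$ satisfies $\E\chi(\Pi)\le2i$.
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial. The idea is that the points added in step $i$ can all be taken from one random independent set without noticeably changing the distribution.

Let $\tau=t_i-t_{i-1}$. Since $\tau\le id^2/(20D)$, we have
\[
a:=\frac{\tau^2}{t_i}\le\frac{d^2}{10D}.
\]
Let $\mu_M$ be the sum of $\lambda_{t_{i-1}}$ and the uniform measure of total mass $\tau$ on $I_M$. Let $P$ be the mixture of the laws $\Poi(\mu_M)$ over a uniformly random symmetric matrix $M$, and let $Q=\Poi(\lambda_{t_i})$. One new color suffices for the points added from $I_M$, so $\E_P\chi\le2(i-1)+1$. It remains to show that $\E_Q\chi\le\E_P\chi+1$.

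Let $M$ and $M'$ be independent and let $\kappa=\dim\ker(M-M')$, so that $|I_M\cap I_{M'}|=2^\kappa-1$. By \eqref{eq:poi2},
\[
\Var_Q\Big(\frac{dP}{dQ}\Big)=\E e^{aR}-1,\qquad\text{where}\qquad R=\frac{D(2^\kappa-1)}{D-1}-1.
\]
Proposition~\ref{prop:symplectic} gives $\E R=0$, and $\kappa\le d$ gives $|R|\le2^\kappa$. The function $x^22^{-x}$ is decreasing for $x\ge3$, so
\[
a2^\kappa\le\tfrac1{10}d^22^{\kappa-d}\le\tfrac1{10}\max(\kappa,3)^2\le1+\kappa^2/10.
\]
Using $e^x-1-x\le x^2e^{|x|}$ and the tail bound on $\kappa$, we obtain
\[
\E e^{aR}-1\le a^2\sum_{j\ge0}4\cdot2^{-j(j+1)/2}\cdot4^je^{1+j^2/10}=O(a^2).
\]
The series converges because $(\ln2)/2>1/10$.

Adding a point changes $\chi$ by at most $1$, so $\Var_Q\chi\le t_i\le Dd^2$. By the Cauchy--Schwarz inequality,
\[
|\E_Q\chi-\E_P\chi|\le\sqrt{\Var_Q\Big(\frac{dP}{dQ}\Big)\Var_Q\chi}=O\Big(\frac{d^3}{\sqrt D}\Big),
\]
which is at most $1$ when $d$ is large.
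\end{proof}

\subsection{A Product Construction}

To obtain small values of $\epsilon$ we need many copies of $W$, and some of them will receive samples that need many colors. A construction of Erd\H{o}s~\cite{Erd62} lets us tolerate these copies. We include the short proof of the form that we use.

\begin{proposition}\label{prop:erdos}
There are positive constants $\beta,r_0,\chi_0$ such that for every $r\ge r_0$, some $\chi_0$-colorable graph $\Gamma$ on $r$ vertices has independence number at most $r/64$ and has the property that every set of at most $\beta r$ vertices induces a $3$-colorable graph.
\end{proposition}

\begin{proof}
Let $A=2^{15}$, $\beta=(4e)^{-2}A^{-3}$, and $r_0=1/\beta$. Include each edge independently with probability $A/r$. An independent set of size $\lceil r/64\rceil$ exists with probability at most $2^re^{-2r}<1/2$. A minimal set of $t$ vertices that is not $3$-colorable induces minimum degree at least $3$, and so spans at least $3t/2$ edges. For $t\le\beta r$, the expected number of $t$-sets with that many edges is at most $(er/t)^t(At/r)^{3t/2}\le4^{-t}$. These bounds sum to at most $1/3$, so some graph avoids both events. Its vertices can be split into $\lceil2/\beta\rceil$ sets of size at most $\beta r$, so we can take $\chi_0=3\lceil2/\beta\rceil$.
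\end{proof}

Let $\Lambda$ be the graph obtained by replacing each vertex $v$ of $\Gamma$ with a copy $W_v$ of $W$, and joining $W_u$ completely to $W_v$ for each edge $uv$ of $\Gamma$. It has fewer than $rD^2$ vertices.

\begin{lemma}\label{lem:productfar}
If $D\ge4$, then every coloring of $\Lambda$ with at most $8D$ colors has at least $2^{-13}rD^3$ monochromatic edges.
\end{lemma}

\begin{proof}
Let $C$ be a color class, let $e(C)$ be the number of edges that it spans, and set $\nu_v=|C\cap W_v|/D$. Writing $x_+=\max(x,0)$, Proposition~\ref{prop:symplectic} gives
\[
\frac{e(C)}{D^2}\ge\frac14\sum_v\nu_v(\nu_v-1)_++\sum_{uv\in E(\Gamma)}\nu_u\nu_v.
\]
Let $U=\{v:\nu_v>1/32\}$. Removing one endpoint of each edge inside $U$ leaves an independent set of $\Gamma$, so $|U|\le r/64+2^{10}\sum_{uv\in E(\Gamma)}\nu_u\nu_v$. Every $v$ satisfies $\nu_v\le\frac1{32}+2\cdot\one_{v\in U}+\nu_v(\nu_v-1)_+$. Therefore
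\[
\frac{|C|}D=\sum_v\nu_v\le\frac r{16}+2^{11}\frac{e(C)}{D^2}.
\]
Summing over the color classes gives $r(D-1)\le rD/2+2^{11}D^{-2}\sum_Ce(C)$. The lemma follows because $D/2-1\ge D/4$.
\end{proof}

\begin{lemma}\label{lem:productsample}
There is a constant $\gamma>0$ such that for all sufficiently large $d$, any $s\le\gamma rDd^2$ independent uniformly random vertices of $\Lambda$ induce a $4D$-colorable graph with probability at least $4/5$.
\end{lemma}

\begin{proof}
Let $i=\lfloor\beta D/(20\chi_0)\rfloor$, so that $t_i=\Omega(Dd^2)$ for large $d$. Draw an independent multiset $\Pi_v$ from $\Poi(\lambda_{t_i})$ in each copy $W_v$. Call $v$ \emph{heavy} if $\chi(\Pi_v)>D/\chi_0$. By Lemma~\ref{lem:chromatic} and Markov's inequality, each $v$ is heavy with probability at most $\beta/10$. So with probability at least $9/10$ there are at most $\beta r$ heavy vertices.

In that case the heavy vertices induce a $3$-colorable subgraph of $\Gamma$. Each $W_v$ is $D$-colorable, so $3D$ colors suffice for all the points in heavy copies. For the other copies, give each of the $\chi_0$ color classes of $\Gamma$ its own palette of $\lfloor D/\chi_0\rfloor$ new colors. In total we use at most $4D$ colors.

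The union of the multisets $\Pi_v$ consists of a Poisson number of independent uniform vertices of $\Lambda$, with mean $rt_i$. For large $d$, this number is at least $rt_i/2$ with probability at least $9/10$. The lemma follows for any $\gamma$ with $\gamma Dd^2\le t_i/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:col}}

The upper bound is Corollary~\ref{cor:shpp}, since $k$-colorability is a semi-homogeneous partition property. The lower bound is the following statement.

\begin{collower}[Precise formulation of the lower bound]
There are constants $c,c'>0$ such that for all $k\ge2$, $0<\epsilon\le c/k$, and sufficiently large $n$, some graph $G$ on $n$ vertices is $\epsilon$-far from $k$-colorable and yet satisfies
\[
\Pr[G[S]\text{ is $k$-colorable}]\ge2/3
\]
for a uniformly random set $S$ of any size $s\le c'\ln^2k/\epsilon$.
\end{collower}

\begin{proof}
Let $k_0$ be a large constant, and suppose first that $k\ge k_0$. Choose $D=2^d$ with $4D\le k<8D$, and let $r=\lfloor1/(2^{14}D\epsilon)\rfloor$. If $c$ is small enough, then $r\ge r_0$ and the graph $\Lambda$ is defined. Let $G$ be the blow-up of $\Lambda$ in which each vertex is replaced by an independent set of size $\lfloor n/|V(\Lambda)|\rfloor$ or $\lceil n/|V(\Lambda)|\rceil$.

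Given a $k$-coloring of $G$, choose a random representative from each of these sets. By Lemma~\ref{lem:productfar}, the representatives always span at least $2^{-13}rD^3$ monochromatic edges. Taking expectations shows that the number of monochromatic edges in $G$ is at least
\[
\left\lfloor\frac n{rD^2}\right\rfloor^2\frac{rD^3}{2^{13}}=(1-o(1))\frac{n^2}{2^{13}rD}\ge\epsilon n^2.
\]
So $G$ is $\epsilon$-far from $k$-colorable. As $n\to\infty$, the projections to $\Lambda$ of the $s$ sampled vertices converge in distribution to independent uniform vertices, and a coloring of the projections lifts to $G[S]$. Since $rDd^2=\Omega(\ln^2k/\epsilon)$, Lemma~\ref{lem:productsample} completes this case.

If $k<k_0$, we only need the bound $\Omega(1/\epsilon)$, which is known~\cite{AK02} and has the following short proof. Take $c\le1/(16k_0)$. Let $G$ be the complete $(k+1)$-partite graph with one part of size $\lceil4k\epsilon n\rceil$ and $k$ larger, nearly equal parts, each of size at least $n/(2k)$. Under any $k$-coloring, every transversal of the parts contains a monochromatic edge. By averaging, the number of monochromatic edges is at least the product of the two smallest part sizes, which exceeds $\epsilon n^2$. A sample of at most $1/(16k\epsilon)$ vertices misses the small part with probability at least $3/4-o(1)$, and is then $k$-colorable.
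\end{proof}

\begin{thebibliography}{BHHS11}

\bibitem[ABE+96]{ABELS96}
Andres Albanese, Johannes Bl\"omer, Jeff Edmonds, Michael Luby, and Madhu Sudan.
Priority encoding transmission.
\emph{IEEE Transactions on Information Theory}, 42(6), 1996.

\bibitem[AIM14]{AIM14}
Scott Aaronson, Russell Impagliazzo, and Dana Moshkovitz.
AM with multiple Merlins.
In \emph{CCC}, 2014. arXiv:1401.6848.

\bibitem[AK02]{AK02}
Noga Alon and Michael Krivelevich.
Testing $k$-colorability.
\emph{SIAM Journal on Discrete Mathematics}, 15(2), 2002.

\bibitem[AS03]{AS03}
Noga Alon and Asaf Shapira.
Testing satisfiability.
\emph{Journal of Algorithms}, 47(2), 2003.

\bibitem[BCC+26]{BCC26}
Martino Bernasconi, Matteo Castiglioni, Andrea Celli, Gabriele Farina, and Giulio Malavolta.
A subsampling theorem for constraint satisfaction problems with large arity.
arXiv:2608.00203, 2026.

\bibitem[BHHS11]{BHHS11}
Boaz Barak, Moritz Hardt, Thomas Holenstein, and David Steurer.
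Subsampling mathematical relaxations and average-case complexity.
In \emph{SODA}, 2011. arXiv:0911.5526.

\bibitem[BS23]{BS23}
Eric Blais and Cameron Seth.
Testing graph properties with the container method.
In \emph{FOCS}, 2023. arXiv:2308.03289.

\bibitem[BS24]{BS24}
Eric Blais and Cameron Seth.
New graph and hypergraph container lemmas with applications in property testing.
In \emph{STOC}, 2024. arXiv:2403.18777.

\bibitem[BT04]{BT04}
Andrej Bogdanov and Luca Trevisan.
Lower bounds for testing bipartiteness in dense graphs.
In \emph{CCC}, 2004.

\bibitem[Erd62]{Erd62}
Paul Erd\H{o}s.
On circuits and subgraphs of chromatic graphs.
\emph{Mathematika}, 9, 1962.

\bibitem[FR21]{FR21}
Nimrod Fiat and Dana Ron.
On efficient distance approximation for graph properties.
In \emph{SODA}, 2021.

\bibitem[GGR98]{GGR98}
Oded Goldreich, Shafi Goldwasser, and Dana Ron.
Property testing and its connection to learning and approximation.
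\emph{Journal of the ACM}, 45(4), 1998.

\bibitem[GS25]{GS25}
Lior Gishboliner and Asaf Shapira.
Polynomial property testing.
arXiv:2508.16878, 2025.

\bibitem[KS26]{KS26}
Kushnir and Shapira, 2026.
Results and conjecture as reported in~\cite{Xu26}.

\bibitem[LP17]{LP17}
G\"unter Last and Mathew Penrose.
\emph{Lectures on the Poisson Process}.
Cambridge University Press, 2017.

\bibitem[LSM01]{LSM01}
John Langford, Matthias Seeger, and Nimrod Megiddo.
An improved predictive accuracy bound for averaging classifiers.
In \emph{ICML}, 2001.

\bibitem[MS08]{MS08}
Claire Mathieu and Warren Schudy.
Yet another algorithm for dense max cut: go greedy.
In \emph{SODA}, 2008.

\bibitem[RYH97]{RYH97}
James R. Roche, Raymond W. Yeung, and Ka Pun Hau.
Symmetrical multilevel diversity coding.
\emph{IEEE Transactions on Information Theory}, 43(3), 1997.

\bibitem[SFBL98]{SFBL98}
Robert E. Schapire, Yoav Freund, Peter Bartlett, and Wee Sun Lee.
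Boosting the margin: a new explanation for the effectiveness of voting methods.
\emph{Annals of Statistics}, 26(5), 1998.

\bibitem[Soh12]{Soh12}
Christian Sohler.
Almost optimal canonical property testers for satisfiability.
In \emph{FOCS}, 2012.

\bibitem[TW06]{TW06}
Zhongming Tang and Zhe-xian Wan.
Symplectic graphs and their automorphisms.
\emph{European Journal of Combinatorics}, 27, 2006. arXiv:math/0411452.

\bibitem[VC71]{VC71}
Vladimir Vapnik and Alexey Chervonenkis.
On the uniform convergence of relative frequencies of events to their probabilities.
\emph{Theory of Probability and Its Applications}, 16(2), 1971.

\bibitem[Xu26]{Xu26}
Bangjie Xu.
An improved bound for testing $k$-colorability.
arXiv:2610.31489, 2026.

\end{thebibliography}

\end{document}
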